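\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\bE{\mathbf E}
\def\ux{\underline x}
\def\uy{\underline y}
\def\uc{\underline c}
\def\ug{\underline g}
\def\mc{\mathcal}

\begin{document}

\title[Counting conjugacy classes of solutions]
{Counting solutions and conjugacy classes of solutions to equations over hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to polynomial factors, how many solutions and how many conjugacy classes of solutions a system of equations and inequations over a hyperbolic group has in a ball. The growth is polynomially bounded or exponential, and in the torsion-free case its exponent is a rational multiple of the exponent of the group. We give an algorithm that computes the exponent exactly and decides whether there are finitely many classes. Torsion, coefficients and existentially quantified variables are allowed. We also find a torsion-free hyperbolic group in which immutability is undecidable, answering a question of Groves and Wilton.
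\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the size of the solution set of a system of equations and inequations over a hyperbolic group. One can decide whether this set is empty. This is due to Makanin \cite{Mak} for free groups; to Rips and Sela \cite{RS}, Sela \cite{Sela} and Dahmani \cite{Dah} for torsion-free hyperbolic groups; and to Dahmani and Guirardel \cite{DG} in general.

Groves and Wilton \cite{GW} showed that over a torsion-free hyperbolic group one can decide whether there are finitely many solutions and, for a coefficient-free system, whether there are finitely many conjugacy classes of solutions. Ciobanu and Elder \cite{CE} described the solution set over any hyperbolic group as an EDT0L language, and thereby extended the first of these results to groups with torsion, with an algorithm that runs in polynomial space.

These theorems separate the finite from the infinite. We go on to count solutions, and conjugacy classes of solutions, when there are infinitely many.

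Let $\Gamma$ be a hyperbolic group with a finite generating set $\mc A$, and let $B(r)$ be the ball of radius $r$. A finite system $\Sigma(\ux,\uy)=1$, $\Lambda(\ux,\uy)\neq1$ with coefficients in $\Gamma$, where $\ux=(x_1,\dots,x_n)$, has the \emph{solution set}
\[
D=\{\ug\in\Gamma^n \mid \exists\uy\ \ \Sigma(\ug,\uy)=1,\ \Lambda(\ug,\uy)\ne1\}.
\]
The tuple $\uy$ may be empty, as it is in \cite{GW}. Let $N(r)$ be the cardinality of $D\cap B(r)^n$, and let $\bar N(r)$ be the number of conjugacy classes of $n$-tuples that meet $D\cap B(r)^n$. For $H\le\Gamma$ we write $Z(H)$ for the centralizer of $H$, and
$\omega(H)=\limsup\frac1r\log|H\cap B(r)|$ for its growth exponent.

\begin{thmA}\label{t:growth}
Let $\Gamma$ be a hyperbolic group and $D\subseteq\Gamma^n$ a non-empty solution set. There are $\alpha,\bar\alpha,\kappa\geq0$ such that, for all sufficiently large $r$,
\[
r^{-\kappa}e^{\alpha r}\le N(r)\le r^{\kappa}e^{\alpha r}
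\quad\text{and}\quad
r^{-\kappa}e^{\bar\alpha r}\le \bar N(r)\le r^{\kappa}e^{\bar\alpha r}.
\]
Each of $\alpha$ and $\bar\alpha$ has the form $\sum_{j=1}^k\ell_j\,\omega(Z(E_j))$, where $0\le k\le n$, the $\ell_j$ are positive rationals and the $E_j$ are finite subgroups of $\Gamma$.

If $\Gamma$ is torsion-free and non-elementary, then $\alpha/\omega(\Gamma)$ and $\bar\alpha/\omega(\Gamma)$ are rational numbers that do not depend on $\mc A$.
\end{thmA}

In particular, intermediate growth does not occur. In the torsion-free case $\alpha/\omega(\Gamma)$ is a kind of dimension of $D$. It takes every non-negative rational value (Example \ref{e:values}), but for $n=1$ it is zero or the reciprocal of an integer. The polynomial factors are needed: the equations $[x_i,a]=1$, with $a$ of infinite order, have about $r^n$ solutions in $B(r)^n$.

\begin{thmA}\label{t:algorithm}
There is an algorithm whose input is a finite presentation of a hyperbolic group $\Gamma$, possibly with torsion, together with a finite system as above, and which does the following.
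\begin{enumerate}
\item It decides whether $D$ meets only finitely many conjugacy classes, and if so it outputs one element of $D$ from each of them.
\item If $D\ne\emptyset$, it computes $\alpha$ and $\bar\alpha$ exactly: it outputs expressions for them as in Theorem \ref{t:growth}, and the real algebraic numbers $e^{\alpha}$ and $e^{\bar\alpha}$.
\end{enumerate}
\end{thmA}

Thus one can decide whether the set of conjugacy classes of solutions is finite, infinite with polynomially bounded growth, or of exponential growth. The main theorem of \cite{GW} is the case of (1) in which $\Gamma$ is torsion-free and there are no coefficients and no variables $\uy$. Part (1) follows quite quickly from \cite{CE} and a variant of the short representatives used in \cite{DaGr,GW,DG2}. The bulk of the paper is devoted to Theorem \ref{t:growth} and part (2).

As far as we know, Theorem \ref{t:growth} is new even for free groups. Finer counts are known for particular quadratic equations. Park \cite{Park} found the asymptotic number of conjugacy classes of commutators in a free group, and Chakraborty, Choi and Nag \cite{CCN} count elements and conjugacy classes of fixed genus in hyperbolic groups. In a qualitative direction, Bestvina and Feighn introduced negligible sets, and Kharlampovich and Myasnikov \cite{KM} showed that definable subsets of a free group are negligible or co-negligible.

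Here is the idea of the proof for torsion-free $\Gamma$. A solution in $\Gamma*\langle t_1,\dots,t_k\rangle$ gives a family of solutions in $\Gamma$, and the growth exponent of this family is the value of a small linear program. We show that polynomially many such families account for all of $D\cap B(r)^n$. Only finitely many linear programs matter, and they can be found by solving equations with rational constraints.

Our main tool is the canonical representatives of \cite{RS,DG}. The observation that the lengths in a solution of a word equation determine it, apart from letters that can be changed at will, is used by Plandowski and Rytter \cite{PR}, and over hyperbolic groups by Diekert, Kharlampovich and Mohajeri Moghaddam \cite{DKM}. Other borrowed ideas are credited where they appear.

Groves and Wilton applied their theorem to enumerate the \emph{immutable} subgroups of a torsion-free hyperbolic group $\Gamma$: the finitely generated subgroups with finitely many conjugacy classes of embeddings in $\Gamma$. They asked whether immutability is decidable \cite[Question 7.12]{GW}. In \cite{GW2} they showed that no algorithm works for all $\Gamma$ at once, and left the question open for a fixed group. A modification of their argument settles it.

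\begin{thmA}\label{t:immutable}
There is a torsion-free hyperbolic group $\Gamma$ for which no algorithm decides whether a finite subset of $\Gamma$ generates an immutable subgroup.
\end{thmA}

The paper is organized as follows. Section \ref{s:param} introduces parametric solutions and their linear programs. The lower bounds of Theorem \ref{t:growth} are proved in Section \ref{s:lower} and the upper bounds in Section \ref{s:upper}. Sections \ref{s:compute} and \ref{s:finite} contain the two halves of Theorem \ref{t:algorithm}. In Section \ref{s:immutable} we prove Theorem \ref{t:immutable} and ask some questions.

\section{Equations and parametric solutions}\label{s:param}

\subsection{Background}
Fix $\Gamma$, $\mc A$ and the system. Write $|\cdot|$ for word length, $d$ for the word metric and $(a,b)_p$ for the Gromov product. Let $\delta$ be a positive integer such that $(a,b)_p\ge\min\{(a,c)_p,(c,b)_p\}-\delta$ always holds; one can be computed from a presentation \cite{Pap}. The limit set of a subgroup $H$ is denoted by $\partial H$. We use the following standard facts, for which see \cite{BH,GH,E+}.

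\begin{enumerate}[(H1)]
\item Finite subgroups are conjugate into a ball of computable radius, and their centralizers are quasiconvex.
\item Only finitely many elements fix three given points of $\partial\Gamma$. If $H$ is non-elementary then $\partial H$ is perfect, $H$ acts minimally on it, and the attracting points of infinite-order elements of $H$ are dense in it.
\item If $H$ is elementary then $|H\cap B(r)|=O(r)$. If $H$ is non-elementary and quasiconvex then $\omega(H)>0$, and $e^{-\omega(H)r}|H\cap B(r)|$ is bounded away from $0$ and $\infty$ \cite[Th\'eor\`eme 7.2]{Coo}.
\item If $(p_{i-1},p_{i+1})_{p_i}\le K$ for all $i$, and the distances $d(p_i,p_{i+1})$ are large enough in terms of $K$ and $\delta$, then the piecewise geodesic through the $p_i$ is a quasigeodesic with constants depending only on $K$ and $\delta$.
\item The geodesic words form a regular language, as do the shortlex geodesic words. For $u\in\Gamma$, the pairs $(w,w')$ of geodesic words with $w'=_\Gamma u^{-1}wu$ are accepted by a synchronous two-tape automaton. All these automata can be constructed.
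\end{enumerate}

A \emph{constraint} requires a variable to lie in the image of a given regular language of quasigeodesic words with given constants. These are the quasi-isometrically embeddable rational constraints of \cite{DG}.

\begin{theorem}[{\cite[Theorem 1]{DG}}]\label{t:DG}
There is an algorithm that, given a presentation of a hyperbolic group and a finite system of equations, inequations and constraints over it, decides whether there is a solution.
\end{theorem}

\subsection{Closed subgroups}
Let $K$ be a finite subgroup with $Z(K)$ non-elementary, and let $E(K)$ be the pointwise stabilizer of $\partial Z(K)$ in $\Gamma$. We call a finite subgroup $K$ \emph{closed} if $Z(K)$ is non-elementary and $E(K)=K$.

\begin{lemma}\label{l:closure}
The group $E(K)$ is closed and contains $K$, and $Z(E(K))$ has finite index in $Z(K)$.
\end{lemma}
\begin{proof}
Elements of $K$ move points of $Z(K)$ a bounded distance, so $K\le E(K)$. The group $E(K)$ is finite by (H2) and is normalized by $Z(K)$. So $Z(E(K))$ has finite index in $Z(K)$, and the two have the same limit set.
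\end{proof}

Fix a finite set $\mc E$ of closed subgroups that contains a conjugate of every closed subgroup. If $\Gamma$ is torsion-free and non-elementary then $\mc E$ consists of the trivial subgroup, and the reader may wish to keep this case in mind.

\subsection{Parametric solutions}
For a tuple $\bE=(E_1,\dots,E_k)$ of members of $\mc E$, with $k\ge0$, put $\omega_j=\omega(Z(E_j))$ and
\[
\Gamma_{\bE}=\langle\Gamma,t_1,\dots,t_k\mid [t_j,e]=1\text{ for }e\in E_j\rangle .
\]
This is an iterated HNN extension over finite groups, so it is hyperbolic. A \emph{parameter} is a tuple $\uc\in\prod_jZ(E_j)$. It defines a retraction $\Gamma_\bE\to\Gamma$ with $t_j\mapsto c_j$, which we write $g\mapsto g(\uc)$.

A word
\begin{equation}\label{e:word}
w=\gamma_0t_{j_1}^{\epsilon_1}\gamma_1\cdots t_{j_s}^{\epsilon_s}\gamma_s
\qquad(\gamma_i\in\Gamma,\ \epsilon_i=\pm1)
\end{equation}
is \emph{reduced} if it has no subword $t_j^{\epsilon}\gamma t_j^{-\epsilon}$ with $\gamma\in E_j$. It is \emph{cyclically reduced} if $s\geq1$, $\gamma_0=1$ and $ww$ is reduced. Every element is conjugate into $\Gamma$ or conjugate to a cyclically reduced word. By Britton's Lemma all reduced words for $g$ contain the same number $|g|_j$ of letters $t_j^{\pm1}$, and no word for $g$ contains fewer.

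\begin{definition}
A \emph{parametric solution} is a solution $\Phi$ of $\Sigma=1$, $\Lambda\neq1$ in some $\Gamma_\bE$. The letter $t_j$ is \emph{active} if $|\Phi(x_i)|_j>0$ for some $i$. It is \emph{cyclically active} if one of the elements $\Phi(x_i)$ or $\Phi(x_ix_{i'})$ is conjugate to a cyclically reduced word containing $t_j^{\pm1}$. We call such a word a \emph{witness} for $t_j$.
\end{definition}

A witness $w$ has $|w^m|_j\to\infty$, so cyclically active letters are active.

\begin{lemma}\label{l:inactive}
If $t_j$ is not active then $\Phi(\ux)(\uc)$ does not depend on $c_j$. If $t_j$ is not cyclically active then the conjugacy class of $\Phi(\ux)(\uc)$ does not depend on $c_j$.
\end{lemma}
\begin{proof}
The first claim is clear. For the second, view $\Gamma_\bE$ as an HNN extension, with stable letter $t_j$, of the subgroup $\Gamma'$ generated by $\Gamma$ and the other letters. All $\Phi(x_i)$ and $\Phi(x_ix_{i'})$ are elliptic in the Bass--Serre tree. By \cite[I.6.5]{Serre} the $\Phi(x_i)$ fix a common vertex, so the tuple $\Phi(\ux)$ is conjugate into $\Gamma'$.
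\end{proof}

\begin{definition}
Let $J$ be the set of indices of the active letters of $\Phi$. Define
\[
\alpha(\Phi)=\max\Big\{\sum_{j\in J}\omega_j\ell_j\ \Big|\ \ell_j\ge0,\ \ \sum_{j\in J}|\Phi(x_i)|_j\,\ell_j\le1\text{ for }1\le i\le n\Big\}.
\]
Define $\bar\alpha(\Phi)$ in the same way from the cyclically active letters. When $D\neq\emptyset$, let $\alpha$ and $\bar\alpha$ be the suprema of $\alpha(\Phi)$ and $\bar\alpha(\Phi)$ over all parametric solutions.
\end{definition}

The feasible region is a rational polytope contained in $[0,1]^J$. We will show that these numbers $\alpha$ and $\bar\alpha$ satisfy Theorem \ref{t:growth}.

\section{If there is a parametric solution}\label{s:lower}

\subsection{Generic parameters}
We need a large supply of parameters that preserve inequations. Arguments of this kind go back to Baumslag in free groups and to Ol'shanskii \cite{Ol} in the presence of torsion. The additional point here is to keep count.

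\begin{lemma}\label{l:nowhere}
If $E$ is closed and $\gamma\in\Gamma\smallsetminus E$, then the set of points of $\partial Z(E)$ fixed by $\gamma$ is nowhere dense in $\partial Z(E)$.
\end{lemma}
\begin{proof}
For a non-empty open $O\subseteq\partial Z(E)$, the pointwise stabilizer $S(O)\le\Gamma$ is finite, of bounded order. Suppose that $\gamma\in S(O)$, and choose such an $O$ with $|S(O)|$ maximal. Then $S(O')=S(O)$ for every non-empty open $O'\subseteq O$.

Let $z\in Z(E)$ have infinite order and attracting point in $O$. For each $m$ we have $S(z^{-m}O)\le S(O\cap z^{-m}O)=S(O)$. The first and last groups are conjugate, hence equal. So $\gamma$ fixes $\bigcup_m z^{-m}O$ pointwise. This union omits at most one point of $\partial Z(E)$, so $\gamma\in E(E)=E$, a contradiction.
\end{proof}

\begin{lemma}\label{l:generic}
Let $W$ be a finite set of reduced words in $\Gamma_\bE$. There are a constant $C$ and subsets $U_j\subseteq Z(E_j)$ with the following properties.
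\begin{enumerate}
\item $|U_j\cap B(\ell)|\ge e^{\omega_j\ell}/C$ for all $\ell\ge C$.
\item If $w\in W$ is non-trivial and $\uc\in\prod_i U_i$, then $w(\uc)\ne1$.
\item Let $w\in W$ contain $t_j^{\pm1}$, and let $g\in\Gamma$ and $r\ge1$. As $\uc$ ranges over the elements of $\prod_i(U_i\cap B(r))$ with $w(\uc)=g$, the coordinate $c_j$ takes at most $Cr^2$ values. If $w$ is cyclically reduced, the same holds for the condition that $w(\uc)$ be conjugate to $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{junction} is a subword $t_j^{\epsilon}\gamma t_{j'}^{\epsilon'}$ of a word in $W$, or of the square of a cyclically reduced word in $W$. Choose points $\xi_j^{\pm}\in\partial Z(E_j)$, one at a time, so that
\[
\xi_j^{-\epsilon}\neq\gamma\,\xi_{j'}^{\epsilon'}\quad\text{for every junction.}
\]
If $(j',\epsilon')\ne(j,-\epsilon)$, this condition forbids one value for whichever point is chosen later. Otherwise $\gamma\notin E_j$, and it forbids a nowhere dense set by Lemma \ref{l:nowhere}. So the choice is possible.

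There are therefore a constant $K$ and open neighbourhoods $O_j^\pm$ of $\xi_j^\pm$ in $\Gamma\cup\partial\Gamma$ such that, for every junction, $(a,\gamma b)_1\le K$ whenever $a\in O_j^{-\epsilon}\cap\Gamma$ and $b\in O_{j'}^{\epsilon'}\cap\Gamma$. Shrink the neighbourhoods so that they miss $B(L)$, where $L$ is large in terms of $K$, $\delta$ and $W$. Put
\[
U_j=\{c\in Z(E_j)\mid c\in O_j^+,\ c^{-1}\in O_j^-\}.
\]

Given $\eta^+,\eta^-\in\partial Z(E_j)$, minimality provides $a,b\in Z(E_j)$ with $a\eta^+\in O_j^+$ and $b^{-1}\eta^-\in O_j^-$. Then $acb\in U_j$ for every $c\in Z(E_j)$ such that $(c,c^{-1})$ is close enough to $(\eta^+,\eta^-)$. By compactness, finitely many pairs $(a,b)$ serve for all but finitely many $c$. Now (1) follows from (H3).

Let $w\in W$ be as in \eqref{e:word}, with $s\ge1$, and let $\uc\in\prod_iU_i$. Put $p_0=1$ and $p_i=p_{i-1}\gamma_{i-1}c_{j_i}^{\epsilon_i}$. Then
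\[
d(p_{i-1},p_i)\ge L-|\gamma_{i-1}|\quad\text{and}\quad(p_{i-1},p_{i+1})_{p_i}\le K+|\gamma_{i-1}|.
\]
By (H4) the $p_i$ lie along a long quasigeodesic, with constants independent of $L$ and $\uc$. Since $w(\uc)=p_s\gamma_s$, this proves (2).

Suppose that $j_i=j$, so that $c_j$ is determined by $p_{i-1}^{-1}p_i$. If $w(\uc)=g$, then $p_{i-1}$ and $p_i$ lie boundedly near a fixed geodesic from $1$ to $g$, which has length $O(r)$. This gives $O(r^2)$ values of $c_j$.

If $w$ is cyclically reduced, the points $w(\uc)^mp_i$, for $m\in\Z$ and $1\le i\le s$, lie along a uniform quasigeodesic line $A(\uc)$ that is invariant under $w(\uc)$. Fix one parameter $\uc^0$ with $w(\uc^0)$ conjugate to $g$. For any other such $\uc$, a translate of $A(\uc)$ has the same endpoints as $A(\uc^0)$, and so lies uniformly near it. Hence $c_j$ is determined by $p^{-1}p'$, for two points $p,p'$ near $A(\uc^0)$ with $d(p,p')=O(r)$. Modulo $\langle w(\uc^0)\rangle$ there are $O(r)$ choices of $p$, and then $O(r)$ choices of $p'$.
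\end{proof}

\subsection{Discarding letters}

\begin{lemma}\label{l:discard}
Let $\Phi$ be a parametric solution and $J\subseteq\{1,\dots,k\}$. There is a parametric solution $\Psi$ in $\Gamma_{(E_j)_{j\in J}}$ such that $|\Psi(x_i)|_j=|\Phi(x_i)|_j$ for all $i$ and all $j\in J$. Each $t_j$ with $j\in J$ that is cyclically active for $\Phi$ is cyclically active for $\Psi$.
\end{lemma}
\begin{proof}
Take reduced words for the $\Phi(x_i)$ and for the $\Phi(\lambda)$ with $\lambda\in\Lambda$. Take also a witness for each cyclically active $t_j$ with $j\in J$, cyclically permuted to begin with $t_j^{\pm1}$. Cut these words at the letters indexed by $J$. This leaves finitely many reduced words $v$ in $\Gamma$ and the other letters.

By Lemma \ref{l:generic}(2) we can substitute elements $c_j\in Z(E_j)$ for those other letters so that no non-trivial element $ve^{-1}$, with $e\in\{1\}\cup\bigcup_jE_j$, becomes trivial. This substitution keeps each of our words reduced, each witness cyclically reduced, and each $\Phi(\lambda)$ non-trivial. Let $\Psi$ be the image of $\Phi$.
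\end{proof}

Call $\Phi$ \emph{tight} if it has at most $n$ letters and all are active, and \emph{cyclically tight} if moreover all are cyclically active.

\begin{proposition}\label{p:attained}
If $D\neq\emptyset$, there is a tight $\Phi$ with $\alpha(\Phi)=\alpha$ whose linear program has an optimal point with positive rational coordinates. The same holds for $\bar\alpha$, with $\Phi$ cyclically tight.
\end{proposition}
\begin{proof}
For any $\Phi$, the maximum defining $\alpha(\Phi)$ is attained at a vertex of the polytope. This vertex is rational and has at most $n$ non-zero coordinates. Keep only the corresponding letters, using Lemma \ref{l:discard}. The result is a tight solution with the same value and an optimal point of the required kind.

It remains to see that the supremum over tight solutions is attained. There are finitely many $\bE$ with $k\le n$. For fixed $\bE$, the value $\alpha(\Phi)$ of a tight $\Phi$ is a non-increasing function of the entries of the matrix
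\[
M(\Phi)=\big(|\Phi(x_i)|_j\big)_{i,j}.
\]
By Dickson's Lemma, any set of $n\times k$ matrices over $\mathbb N$ has finitely many minimal elements in the entrywise order. So the supremum is attained. The argument for $\bar\alpha$ is the same.
\end{proof}

\begin{proposition}\label{p:lower}
If $D\ne\emptyset$, there is $C'>0$ such that $N(r)\ge r^{-2n}e^{\alpha r}/C'$ and $\bar N(r)\ge r^{-2n}e^{\bar\alpha r}/C'$ for all large $r$.
\end{proposition}
\begin{proof}
Let $\Phi$ and the optimal point $(\ell_j)$ be as in Proposition \ref{p:attained}. Apply Lemma \ref{l:generic} to reduced words for the $\Phi(x_i)$ and $\Phi(\lambda)$, together with witnesses for all letters in the case of $\bar\alpha$. Let $r_0$ be the total length of the $\Gamma$-syllables in these words.

Choose $c_j\in U_j\cap B(\ell_j(r-r_0))$ for each $j$. Then $\Phi(\ux)(\uc)\in D$ by Lemma \ref{l:generic}(2), and
\[
|\Phi(x_i)(\uc)|\le r_0+\sum_j|\Phi(x_i)|_j\,\ell_j(r-r_0)\le r.
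\]
By Lemma \ref{l:generic}(1), the number of choices of $\uc$ is at least a constant times $\exp(r\sum_j\omega_j\ell_j)$. By Lemma \ref{l:generic}(3), each tuple, or each conjugacy class in the case of $\bar\alpha$, arises from $O(r^{2k})$ of them.
\end{proof}

\section{There are no more solutions}\label{s:upper}

The upper bounds rest on the following covering result. Throughout this section, constants and the word `bounded' depend only on $\Gamma$, $\mc A$ and the system.

\begin{proposition}\label{p:cover}
There is an integer $C$ with the following property. For each $r\ge2$ there is a set $\mc F_r$ of at most $r^C$ parametric solutions, each with at most $C$ letters, such that every $\ug\in D\cap B(r)^n$ equals $\Phi(\ux)(\uc)$ for some $\Phi\in\mc F_r$ and some parameter $\uc$ satisfying
\begin{equation}\label{e:budget}
\sum_j|\Phi(x_i)|_j\,\max\{|c_j|-C,0\}\le r\qquad(1\le i\le n).
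\end{equation}
\end{proposition}

Fix $\ug\in D\cap B(r)^n$. We will build $\Phi$ and $\uc$ from $\ug$, and then check that $\Phi(\ux)$ has only polynomially many possible values.

\subsection{Lifting to a virtually free group}
An equation is \emph{triangular} if it has the form $z_1^{\pm1}z_2^{\pm1}z_3^{\pm1}=1$, where the $z_i$ are variables.

\begin{theorem}[{\cite[Lemma 9.9, Propositions 9.8 and 9.10]{DG}}]\label{t:canonical}
There are a virtually free group $V$, acting properly, cocompactly and without inversions on a locally finite tree $T$ with base vertex $o$, and an epimorphism $\pi\colon V\to\Gamma$ whose kernel acts freely on $T$, with the following property. For each finite system of triangular equations there are a constant $\mu$ and a finite set $P\subseteq\ker\pi$ such that every solution $(g_z)$ in $\Gamma$ has lifts $v_z\in\pi^{-1}(g_z)$ for which:
\begin{enumerate}[(a)]
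\item the image of each segment $[o,v_zo]$ in $T/\ker\pi$ is a $(\mu,\mu)$-quasigeodesic;
\item the left-hand side of each equation, evaluated at $(v_z)$, is conjugate in $V$ to an element of $P$.
\end{enumerate}
\end{theorem}

Here $T/\ker\pi$ is the $1$-skeleton of the barycentric subdivision of a Rips complex of $\Gamma$. In \cite{DG} the three lifts in an equation are written as $l_ic_il_{i+1}^{-1}$, with the $c_i$ of bounded length and $\pi(c_1c_2c_3)=1$; this gives (b).

By adding variables, rewrite $\Sigma$ so that it consists of triangular equations and equations $z=\gamma$, where $\gamma\in\Gamma$ and $z$ is a new \emph{coefficient variable}. Now drop the equations $z=\gamma$, and replace each triangular equation $\tau=1$ by $\tau=l_\tau m_\tau l_\tau^{-1}$, with new variables $l_\tau$ and $m_\tau$. Adding still more variables, we obtain a coefficient-free system $\widetilde\Sigma$ in which every equation has the form $z=z'z''$.

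Call the coefficient variables and the $m_\tau$ \emph{frozen}. Call the frozen variables and the $x_i$ \emph{visible}. Theorem \ref{t:canonical} provides a solution $\phi$ of $\widetilde\Sigma$ in $V$ such that:
\begin{itemize}
\item $\pi\phi$ restricts to a solution of $\Sigma=1$, $\Lambda\ne1$ with $\pi\phi(\ux)=\ug$;
\item $\pi\phi(m_\tau)=1$, and $\pi\phi$ gives each coefficient variable its prescribed value;
\item $d_T(o,\phi(z)o)$ is bounded if $z$ is frozen, and is $O(r)$ if $z$ is visible.
\end{itemize}
Any solution of $\widetilde\Sigma$, in a group containing $\Gamma$, that agrees with $\pi\phi$ on the frozen variables restricts to a solution of $\Sigma=1$. Note that we have no bound on the lengths of the invisible variables.

Let $F$ be a free normal subgroup of finite index in $V$. Then $Q=V/F$ acts without inversions on the finite graph $Y=T/F$. Let $o_Y$ be the image of $o$. If $X\supseteq Y$ is a connected graph to which the action of $Q$ extends, let $\Pi(X)$ be the group of pairs $(q,w)$, where $q\in Q$ and $w$ is a homotopy class of paths in $X$ from $o_Y$ to $qo_Y$, with product
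\[
(q,w)(q',w')=(qq',\,w\cdot qw').
\]
Since $T\to Y$ is the universal cover, sending $v$ to $vF$ and the image of $[o,vo]$ identifies $V$ with $\Pi(Y)$.

Write $\phi(z)=(q_z,w_z)$ with $w_z$ a reduced path, and denote reversal of paths by a bar. For each equation $z=z'z''$ of $\widetilde\Sigma$ there are factorizations without cancellation
\begin{equation}\label{e:tripod}
w_{z'}=a_1a_2,\qquad q_{z'}w_{z''}=\bar a_2a_3,\qquad w_z=a_1a_3 .
\end{equation}

\subsection{Pairings}
For each $q\in Q$ and each variable $z$, take a simplicial interval $I_{q,z}$ labelled by the path $qw_z$. The group $Q$ permutes these intervals. An interval is called visible or frozen if $z$ is.

A \emph{pairing} is a simplicial isomorphism between two subintervals that preserves the labels of oriented edges. The $Q$-translates of the factorizations \eqref{e:tripod} give a bounded number of pairings. They generate a $Q$-invariant equivalence relation $\sim$ on the oriented edges of the intervals, which is compatible with reversal.

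The next lemma disposes of the invisible variables. Its proof is Makanin's transfer move, in the form used by Agol, Hass and Thurston \cite{AHT}.

\begin{lemma}\label{l:truncate}
The restriction of $\sim$ to the visible intervals is generated by a bounded number of pairings between subintervals of visible intervals.
\end{lemma}
\begin{proof}
We delete the edges of the invisible intervals one at a time. At each step we neither increase the number of pairings nor change the relation on the remaining edges.

Let $e$ be the last edge of what remains of an invisible interval. Discard all identity maps and all pairings whose domain has no edge. No pairing now has $e$ in both its domain and its range. Indeed, the domain and range would coincide and the pairing would be a reflection, whereas a non-trivial reduced path is never equal to its reverse. After inverting some pairings, we may assume that $e$ lies in no range.

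If $e$ lies in no domain, delete it. Otherwise the domains containing $e$ are nested; let $p$ be a pairing with the largest such domain. Replace every other pairing $p'$ whose domain contains $e$ by $p'\circ p^{-1}$. This does not change the relation generated, and now $p$ is the only pairing that involves $e$. So we may delete $e$ from the interval and from the domain of $p$.
\end{proof}

Let $\mc P$ consist of the pairings given by Lemma \ref{l:truncate}, their inverses, and the $Q$-translates of all these. It has bounded size and generates the same relation.

\subsection{Strips}
\emph{Mark} the endpoints of the visible intervals and of the domains of the pairings in $\mc P$. Cut the visible intervals at every vertex that can be carried to a marked vertex by a sequence of pairings in $\mc P$. Call the resulting segments \emph{pieces}.

If the domain of a pairing contains an edge of a piece, then it contains the whole piece and maps it onto a piece. So $\mc P$ generates an equivalence relation on oriented pieces, whose classes we call \emph{strips}. All members of a strip $\sigma$ have the same label $u_\sigma$. The group $Q$ permutes the strips, with $u_{q\sigma}=qu_\sigma$. Moreover:
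\begin{enumerate}
\item[$(*)$] two oriented visible edges are $\sim$-equivalent if and only if they occupy the same position in oriented pieces belonging to the same strip.
\end{enumerate}

The number of strips is bounded, by the usual Kneser--Haken argument (compare \cite{Del}). Take an oriented piece, and a shortest sequence of pairings carrying its initial vertex to a marked vertex. Until the last step is complete the vertex is unmarked, hence interior to the domain of the next pairing, so the piece is carried along. Thus every strip contains an oriented piece that starts at a marked vertex.

Let $\bar\sigma$ denote the reverse of a strip $\sigma$. Suppose that $q\sigma=\bar\sigma$ for some $q\in Q$. Then $u_\sigma$ has even length, because $Q$ acts without inversions. Cut all pieces of all such strips in half, and redefine pieces and strips accordingly. Property $(*)$ persists. Pairings and elements of $Q$ take first halves of oriented pieces to first halves, while reversal takes first halves to second halves. So now $q\sigma\neq\bar\sigma$ for all $q$ and $\sigma$.

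We may therefore choose a $Q$-invariant set $\mc S$ of strips containing exactly one of each pair $\sigma,\bar\sigma$. Choose representatives $\sigma_1,\dots,\sigma_k$ of the $Q$-orbits in $\mc S$. We make these choices as a function of $\mc P$ and the lengths of the visible intervals, without reference to the labels. Let $Q_j$ be the stabilizer of $\sigma_j$. It fixes every edge of $u_j:=u_{\sigma_j}$.

\subsection{Turning strips into letters}
Form a graph $Y^+$ by adding to $Y$, for each $\sigma\in\mc S$, an edge $e_\sigma$ with the same endpoints as $u_\sigma$. Let $Q$ act by $qe_\sigma=e_{q\sigma}$. Sending $e_\sigma$ to $u_\sigma$ defines a retraction $\rho\colon\Pi(Y^+)\to V$.

We relabel the edges of all the intervals, visible or not, by paths in $Y^+$. For $\sigma\in\mc S$, let $u'_\sigma$ be $u_\sigma$ with its first edge removed. Every oriented edge that is $\sim$-equivalent to the first edge of a member of $\sigma$ receives the label $e_\sigma\overline{u'_\sigma}$, and its reverse receives the reverse path. All other edges keep their labels. By $(*)$ and the choice of $\mc S$, these instructions do not conflict, and they change only the first edge of a member of $\sigma$.

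The relabelling preserves endpoints, is $Q$-equivariant, is constant on $\sim$-classes and commutes with reversal. Hence, if $w_z^+$ is the new label of $I_{1,z}$, the paths $w_z^+$ have factorizations of the shape \eqref{e:tripod}, possibly with cancellation. It follows that
\[
\phi^+(z)=(q_z,w_z^+)
\]
is a solution of $\widetilde\Sigma$ in $\Pi(Y^+)$. Clearly $\rho\phi^+=\phi$. The new label of a member of $\sigma\in\mc S$ is homotopic to $e_\sigma$. So, \emph{for visible $z$, the path $w_z^+$ is homotopic to the path that has one edge $e_\sigma$ or $\bar e_\sigma$ for each piece of $I_{1,z}$.}

Next we present $\Pi(Y^+)$. Let $b_j$ be a path in $Y$ from $o_Y$ to the initial vertex of $u_j$. Let $u_j^0$ be a path in $Y$, fixed by $Q_j$, with the same endpoints as $u_j$. Choose both as functions of $Q_j$ and these endpoints, so that they have bounded length. Put
\[
K_j=\{(q,\,b_j\cdot q\bar b_j)\mid q\in Q_j\}\le V,\qquad
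t_j=(1,\,b_j\,e_{\sigma_j}\,\overline{u_j^0}\,\bar b_j).
\]
Then $K_j\cong Q_j$, and $t_j$ commutes with $K_j$.

Collapse each copy of $T$ in the universal cover of $Y^+$. The group $\Pi(Y^+)$ acts on the resulting tree with one orbit of vertices, with stabilizer $V$, and $k$ orbits of edges, with stabilizers $K_j$. By Bass--Serre theory,
\[
\Pi(Y^+)=\langle V,t_1,\dots,t_k\mid [t_j,K_j]=1\rangle .
\]
Let $n_{z,j}$ be the number of pieces of a visible interval $I_{1,z}$ that belong, with one of their orientations, to a strip in $Q\sigma_j$. Then $\phi^+(z)$ is given by a word containing at most $n_{z,j}$ letters $t_j^{\pm1}$, for each $j$.

Put $f_j=\rho(t_j)=(1,\,b_ju_j\overline{u_j^0}\,\bar b_j)$ and $\gamma_j=\pi(f_j)\in Z(\pi K_j)$. Call $j$ \emph{bound} if $\sigma_j$ contains a piece of a frozen interval or if $Z(\pi K_j)$ is elementary. Otherwise call $j$ \emph{free}.

For free $j$, write $E(\pi K_j)=h_jE_jh_j^{-1}$, with $E_j\in\mc E$ and $h_j$ depending only on $K_j$. By Lemma \ref{l:closure},
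\[
\gamma_j=s_jh_jc_jh_j^{-1},
\]
where $c_j\in Z(E_j)$ and $s_j$ lies in a fixed finite transversal to $Z(E(\pi K_j))$ in $Z(\pi K_j)$. Let $\bE$ and $\uc$ be the tuples of these $E_j$ and $c_j$. Define $\theta\colon\Pi(Y^+)\to\Gamma_\bE$ to be $\pi$ on $V$, with
\[
\theta(t_j)=\gamma_j\ \text{ for bound }j,\qquad
\theta(t_j)=s_jh_jt_jh_j^{-1}\ \text{ for free }j.
\]
This respects the relations. Finally, set $\Phi=\theta\phi^+$.

\subsection{The count}

\begin{proof}[Proof of Proposition \ref{p:cover}]
By construction, $\Phi(z)(\uc)=\pi\phi(z)$ for every variable $z$. If $z$ is frozen then $\phi^+(z)$ involves only bound letters, so $\Phi(z)=\pi\phi(z)$. Hence $\Phi$ satisfies $\Sigma=1$. It satisfies $\Lambda\neq1$ because its image $\pi\phi$ does. So $\Phi$ restricts to a parametric solution with a bounded number of letters, and $\Phi(\ux)(\uc)=\ug$.

We check \eqref{e:budget}. For each vertex $p$ of $T$, choose $v_p\in V$ with $v_po$ as close as possible to $p$, and put $\hat p=\pi(v_p)$. The segment $[o,\phi(x_i)o]$ is a lift of $w_{x_i}$, so it is divided into pieces. Let $[p,p']$ be a piece counted by $n_{x_i,j}$, with $j$ free. It is a $V$-translate of a lift of $u_j$ whose endpoints are boundedly close to $o$ and $f_jo$. Therefore
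\[
d(\hat p,\hat p')\ge|c_j|-C_1
\]
for some constant $C_1$.

By Theorem \ref{t:canonical}(a), as $p$ moves along $[o,\phi(x_i)o]$ the point $\hat p$ traces a uniform quasigeodesic, with endpoints boundedly close to $1$ and $g_i$. By stability of quasigeodesics, for any three points in order along it the triangle inequality is an equality up to a bounded error. By induction, for any $m\geq1$ distinct pieces $[p,p']$, the sum of the distances $d(\hat p,\hat p')$ is at most $|g_i|+C_2m$, for some constant $C_2$. Take $C\ge C_1+C_2$, and apply this to all the pieces with $j$ free and $|c_j|>C$. Since $|\Phi(x_i)|_j\le n_{x_i,j}$, we obtain \eqref{e:budget}.

It remains to count. Consider the following data:
\begin{enumerate}[(i)]
\item the elements $q_z$ for visible $z$, the lengths of the visible intervals, and the set $\mc P$, regarded as a set of maps between unlabelled intervals;
\item the endpoints in $Y$ of the paths $u_j$;
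\item the elements $\gamma_j$ for bound $j$, and $s_j$ for free $j$.
\end{enumerate}
The data (i) determine the pieces, the strips, the action of $Q$ on them, and the $\sigma_j$. Together with (ii) they determine $Y^+$, the $K_j$ and $t_j$, the set of free indices, $\bE$, and the elements $\phi^+(x_i)$. Adding (iii) determines $\theta$, and hence $\Phi(\ux)$.

The visible intervals have total length $O(r)$ and $\mc P$ has bounded size, so there are polynomially many possibilities for (i). There are boundedly many possibilities for (ii) and for the $s_j$. If $\sigma_j$ contains a piece of a frozen interval then $|\gamma_j|$ is bounded. For any other bound $j$, the element $\gamma_j$ has length $O(r)$ and lies in one of finitely many elementary subgroups, so it has $O(r)$ possible values.

Thus only polynomially many pairs $(\bE,\Phi(\ux))$ occur. Let $\mc F_r$ contain one parametric solution for each of them, and increase $C$ if necessary.
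\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}]
The lower bounds are Proposition \ref{p:lower}, and Proposition \ref{p:attained} gives the form of $\alpha$ and $\bar\alpha$.

For the upper bounds, fix $\Phi\in\mc F_r$, and let $J$ index its active letters. For a parameter satisfying \eqref{e:budget}, put $\ell_j=\max\{|c_j|-C,0\}$ for $j\in J$. Then $(\ell_j/r)_{j\in J}$ is feasible for the linear program of $\Phi$. So there are at most $(r+1)^C$ possible vectors $(\ell_j)$. By (H3), the number of tuples $(c_j)_{j\in J}$ giving any one of them is at most a constant times
\[
\exp\Big(\sum_{j\in J}\omega_j\ell_j\Big)\le e^{\alpha(\Phi)r}\le e^{\alpha r}.
\]
By Lemma \ref{l:inactive}, $(c_j)_{j\in J}$ determines $\Phi(\ux)(\uc)$. Summing over $\mc F_r$ gives the upper bound for $N(r)$. The same argument with the cyclically active letters gives the upper bound for $\bar N(r)$.

If $\Gamma$ is torsion-free and non-elementary then every $\omega_j$ equals $\omega(\Gamma)$. After dividing by this number, the linear programs are rational and make no reference to $\mc A$.
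\end{proof}

\begin{remark}
By Lemma \ref{l:discard}, $\alpha>0$ if and only if there is a parametric solution with a single letter, which is active. For torsion-free non-elementary $\Gamma$, this says that $N(r)$ grows exponentially exactly when the system has a solution in $\Gamma*\Z$ with some $x_i$ outside $\Gamma$. Likewise, $\bar N(r)$ grows exponentially exactly when there is a solution in $\Gamma*\Z$ with $\ux$ not conjugate into $\Gamma$.
\end{remark}

\begin{example}\label{e:values}
Let $\Gamma$ be torsion-free and non-elementary, and fix $a\ne1$ and $m\geq1$. Let $D=\{(x,x^m,(xa)^m)\mid x\in\Gamma\}$. Suppose that a parametric solution sends $x$ to a reduced word \eqref{e:word}. The elements $\gamma_s\gamma_0$ and $\gamma_sa\gamma_0$ are not both trivial, so one row of $M(\Phi)$ is $m$ times the first row. Hence $\alpha\le\omega(\Gamma)/m$, and $x\mapsto t_1$ shows that equality holds. Since $\alpha$ is additive under products of solution sets, and vanishes for a point, every non-negative rational occurs as $\alpha/\omega(\Gamma)$.
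\end{example}

\section{Computing the exponents}\label{s:compute}

\begin{lemma}\label{l:computeE}
From a presentation of $\Gamma$ one can compute a suitable set $\mc E$, and the real algebraic numbers $e^{\omega(Z(E))}$ for $E\in\mc E$.
\end{lemma}
\begin{proof}
By (H1) we can list finite subgroups representing all conjugacy classes. Let $m$ bound their orders, and put $\nu=2(m!)^2$. In an elementary subgroup, any two $\nu$-th powers commute. So $Z(K)$ is non-elementary if and only if there are $a,b\in Z(K)$ with $[a^\nu,b^\nu]\ne1$. Theorem \ref{t:DG} decides this.

Suppose that $Z(K)$ is non-elementary, and find such $a$ and $b$. An element $\gamma$ lies in $E(K)$ if and only if it commutes with $x^\nu$ for all $x\in Z(K)$. This is necessary because $Z(K)$ normalizes the finite group $E(K)$, and sufficient by the density of attracting points. For a given $\gamma$ the condition is decidable by Theorem \ref{t:DG}. Only finitely many $\gamma$ commute with both $a^\nu$ and $b^\nu$, by (H2), and we can list them by repeatedly asking whether there is a new one. So we can compute $E(K)$ and decide whether $K$ is closed.

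By (H5) we can construct a deterministic automaton, with no useless states, that accepts the shortlex words for the elements of $Z(E)$. The number $e^{\omega(Z(E))}$ is the spectral radius of its adjacency matrix.
\end{proof}

\begin{lemma}\label{l:constraints}
Each of the following conditions on $z\in\Gamma_\bE$ is a constraint that can be constructed: $|z|_j\le m$; $|z|_j\geq1$; and $z$ is represented by a cyclically reduced word containing $t_j^{\pm1}$.
\end{lemma}
\begin{proof}
The reduced words \eqref{e:word} whose syllables are geodesic words in $\mc A$ form a regular language, which maps onto $\Gamma_\bE$. Each of the conditions selects a regular sublanguage.

We check that these words are uniform quasigeodesics. A geodesic word in $\mc A\cup\{t_1,\dots,t_k\}$ is reduced. Two reduced words for the same element have the same sequence of stable letters, and corresponding syllables differ by left and right multiplication by elements of the $E_j$. If these elements have length at most $m_0$, then a word in our language that represents an element of length $L$ has length at most $L+2m_0(L+1)$. The language is closed under taking subwords, so we are done.
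\end{proof}

\begin{proof}[Proof of Theorem \ref{t:algorithm}(2)]
We use the procedure of Valk and Jantzen \cite{VJ} for finding minimal vectors. For each of the finitely many $\bE$ with $k\le n$ we build a list of matrices, initially empty.

At each step, ask whether there is a tight solution $\Phi$ in $\Gamma_\bE$ such that, for every $M$ on the list, some entry of $M(\Phi)$ is smaller than the corresponding entry of $M$. By Lemma \ref{l:constraints} this is a finite disjunction of systems with constraints over the hyperbolic group $\Gamma_\bE$, so Theorem \ref{t:DG} answers the question. If the answer is yes, find such a $\Phi$ by search and add $M(\Phi)$ to the list. By Dickson's Lemma the answer is eventually no.

At that point, the matrix of every tight solution in $\Gamma_\bE$ is entrywise at least some matrix on the list. So $\alpha$ is the largest value of the finitely many linear programs given by the lists. Enumerate their vertices. The objective function at a vertex is a rational combination of the $\omega_j$, so its exponential is a real algebraic number, which we can compute by Lemma \ref{l:computeE}. Such numbers can be compared exactly.

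For $\bar\alpha$, use cyclically tight solutions instead. To require that $t_j$ be cyclically active, add a variable that is conjugate to one of the $x_i$ or $x_ix_{i'}$, and impose on it the third constraint of Lemma \ref{l:constraints}.
\end{proof}

\section{When there are finitely many classes}\label{s:finite}

We use the following consequence of the work of Ciobanu and Elder.

\begin{theorem}[\cite{CE}]\label{t:CE}
Given a hyperbolic group and a finite system of equations, inequations and constraints in variables $\ux,\uy$, one can decide whether $\ux$ takes finitely many values on the set of solutions.
\end{theorem}

Indeed, they construct an EDT0L grammar for the set of all solutions in shortlex form, and show how to project it to a block of coordinates. Finiteness is decidable for EDT0L languages, and even for indexed languages \cite{Hay}. In \cite{CE} the group is fixed, for the sake of the complexity bounds. The construction is nevertheless uniform. What it uses about $\Gamma$ (hyperbolicity constants, automata, and the lifting to $V$ from \cite{DG}) is computable from a presentation, and the underlying algorithm for twisted word equations \cite{DE} takes the alphabet and the twisting group as part of its input.

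So it suffices to select, by constraints, a non-empty finite subset of each conjugacy class. Put $R=4n\delta+1$. Call $\ug\in\Gamma^n$ \emph{centred} if
\[
\sum_i|u^{-1}g_iu|\ge\sum_i|g_i|\quad\text{for all }u\in B(R).
\]

\begin{lemma}\label{l:centred}
Every conjugacy class in $\Gamma^n$ contains a centred tuple, and only finitely many.
\end{lemma}
\begin{proof}
A representative of least total length is centred. For finiteness, fix $\ug$ and put $m=\max_i|g_i|$. Suppose that
\begin{equation}\label{e:long}
d(p,g_lp)=|p^{-1}g_lp|>3m+2R+2\delta
\end{equation}
for some $p\in\Gamma$ and some $l$. We show that $p^{-1}\ug p$ is not centred.

We have $|p|>m+R+\delta$. Let $q$ lie on a geodesic from $1$ to $p$, with $d(q,p)=R$, and let $g$ be any $g_i$. Since $(1,p)_q=0$ and $(1,g^{-1})_q\ge|q|-m>\delta$, we get $(g^{-1},p)_q\le\delta$. That is,
\[
|gq|+R-2\delta\le|gp|\le|gq|+R .
\]
Hence $(gq,gp)_1\ge|gq|-\delta$. As $(q,p)_1=|q|$, it follows that
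\[
(q,gq)_1\ge\min\{|q|,\ (p,gp)_1,\ |gq|-\delta\}-2\delta .
\]
Also, $\big||gq|-|q|\big|$ is at most $m$ and at most $d(p,gp)+2\delta$. Substituting into $d(q,gq)=|q|+|gq|-2(q,gq)_1$ gives
\[
d(q,gq)\le\max\big\{d(p,gp)-2R,\ \min\{m,d(p,gp)\}\big\}+8\delta .
\]
So replacing $p$ by $q$ lengthens each coordinate by at most $8\delta$, and by \eqref{e:long} it shortens the $l$-th coordinate by at least $2R-8\delta$. The total length drops, because $2R>8n\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:algorithm}(1)]
The set $D'$ of all conjugates of elements of $D$ is again a solution set. By (H5), for $u\in B(R)$ and an integer $s$ with $|s|\le2R$, the geodesic words for the elements $x$ with $|u^{-1}xu|-|x|=s$ form a regular language that we can construct. So the set of centred tuples in $D'$ is defined by a finite disjunction of systems with constraints. By Lemma \ref{l:centred}, this set is finite if and only if $D$ meets finitely many conjugacy classes. Theorem \ref{t:CE} decides whether it is.

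If it is finite, list its elements by repeatedly asking, with Theorem \ref{t:DG}, whether there is a new one. Conjugacy of tuples and membership of $D$ are also instances of Theorem \ref{t:DG}. So we can keep one tuple from each class, and search for a conjugate of it that lies in $D$.
\end{proof}

\section{Immutable subgroups}\label{s:immutable}

\subsection{Immutability is undecidable}
By \cite[Lemma 7.2]{GW}, a finitely generated subgroup of a torsion-free hyperbolic group is immutable if and only if it has no non-trivial free splitting and no essential splitting over $\Z$. As in \cite{GW2}, we combine a Rips construction whose kernel has Property (T) with an amalgam. The difference is that here the amalgam is fixed, and only the subgroup varies.

\begin{proof}[Proof of Theorem \ref{t:immutable}]
Let $P$ be a finitely presented group with unsolvable word problem, and let $F$ be free of rank two. By \cite{OW} there is an exact sequence
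\[
1\to N\to G\to P*F\to1,
\]
where $G$ is torsion-free hyperbolic and $N$ is non-trivial with Property (T). In particular $N$ is finitely generated and not cyclic. Lift $F$ to a subgroup of $G$, still denoted by $F$, and put $K=NF$.

There is a retraction $\rho\colon G\to F$, so $F$ is quasiconvex. It is also malnormal. Indeed, suppose that $1\ne f\in F$ and $gfg^{-1}\in F$. Then $\rho(g)^{-1}g$ lies in $\ker\rho$ and centralizes $f$. The centralizer of $f$ is infinite cyclic, so $\rho$ is injective on it, and hence $g=\rho(g)\in F$.

It follows that the double $\Gamma=G*_FG'$ is torsion-free and hyperbolic \cite{BF}. We use primes for the copies in $G'$ of elements and subgroups of $G$. Given a word $w$ in the generators of $P$, lift it to $v\in G$ and put
\[
H_w=\langle vKv^{-1},\ v'K'v'^{-1}\rangle\le\Gamma .
\]
A finite generating set for $H_w$ can be computed from $w$.

If $w\neq1$ in $P$, then $wFw^{-1}\cap F=1$ in $P*F$, so $vKv^{-1}\cap F=1$ in $G$. The same holds in $G'$. By the normal form theorem $H_w\cong K*K'$, which is not immutable.

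If $w=1$ in $P$, then $v\in N$ and $H_w=\langle K,K'\rangle$. Let this group act on a tree with trivial or cyclic edge stabilizers. The subgroup $N$ fixes a vertex, since it has Property (T) \cite{Wat}. This vertex is unique, since $N$ is not cyclic, and so it is fixed by $K$. Similarly $K'$ fixes a vertex. The non-cyclic group $F$ fixes both vertices, so they coincide. Hence $H_w$ fixes a vertex, and is immutable.

An algorithm recognizing immutable subgroups of $\Gamma$ would therefore solve the word problem in $P$.
\end{proof}

\subsection{Questions}
Theorem \ref{t:growth} leaves a polynomial factor undetermined, and when the exponent vanishes this factor is all there is.

\begin{question}
If $\bar\alpha=0$, does $\log\bar N(r)/\log r$ converge? If so, can the limit be computed?
\end{question}

Theorem \ref{t:growth} extends to all existentially definable sets, since these are finite unions of solution sets. Our argument does not handle universal quantifiers.

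\begin{question}
Does Theorem \ref{t:growth} hold for every non-empty first-order definable subset of $\Gamma^n$?
\end{question}

Finally, Dickson's Lemma gives no useful bound on the running time in Section \ref{s:compute}.

\begin{question}
For fixed $\Gamma$, can $\alpha$ and $\bar\alpha$ be computed in polynomial space?
\end{question}

\end{document}
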